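\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}

\begin{document}
\title[Splash singularities for the Einstein--Euler system]{Splash singularities for the Einstein--Euler system with a liquid or physical vacuum boundary}
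\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we consider compact perfect fluid bodies surrounded by vacuum in general relativity. We construct asymptotically flat solutions in which two separate bodies, or two parts of one body, come into contact in finite time while the spacetime curvature stays bounded. The result holds for liquids and for gases with a physical vacuum boundary, and it requires neither symmetry nor a weak field. More precisely, every asymptotically flat fluid state on an analytic self-touching domain is a limit of final states of such solutions, and the velocities at isolated contact points can be prescribed. The main difficulty is that the gravitational field fills the closing gap and couples its two sides. We overcome it by fixing the vacuum field first and solving the equations from the free boundary into the fluid, as a Fuchsian system. The resulting layer is completed to a body by a deformation of the constraint equations.
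\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the collision of fluid bodies in general relativity. We show that the free boundary of a perfect fluid coupled to the Einstein equations can form a splash singularity. This means that two sheets of the boundary touch at a finite time, and that the solution is regular until then.

We work in units $c=8\pi G=1$. A perfect fluid with energy density $\rho$, pressure $p$ and future directed unit velocity $u$, in a spacetime with metric $g$, has the energy-momentum tensor
\[
\cT=(\rho+p)\,u\otimes u+p\,g .
\]
We assume that the fluid is barotropic. As thermodynamic variable we use $\sigma\ge0$, where $\sqrt{1+\sigma}$ is the enthalpy, normalized to $1$ at zero pressure. Then
\begin{equation}\label{eos}
p=P(\sigma),\qquad \rho=2(1+\sigma)P'(\sigma)-P(\sigma).
\end{equation}
Throughout the paper we require that, for a real number $n\ge0$,
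\begin{equation}\label{hyp}
\left\{\begin{array}{l}
P\in C^\infty(0,\infty),\qquad P'>0,\qquad P''\ge0,\\[1mm]
P(\sigma)=\sigma^{n+1}P_0(\sigma),\quad\text{with $P_0$ analytic near $0$ and $P_0(0)>0$.}
\end{array}\right.
\end{equation}
Since $\rho'=P'+2(1+\sigma)P''$, the first line says that $0<dp/d\rho\le1$. The density at the surface is $\rho_0=2P'(0)$. There are two cases.
\begin{itemize}
\item If $n=0$, then $\rho_0>0$ and the fluid is a \emph{liquid}. An example is the hard phase law $p=\rho-\rho_0$.
\item If $n>0$, then $\rho_0=0$ and the fluid is a \emph{gas}. Examples are the relativistic polytropes $P=C(\sqrt{1+\sigma}-1)^{n+1}$ with $n\ge1$, the usual models of neutron star matter.
\end{itemize}

We denote the points of $\R\times\R^3$ by $(t,X)$. The fluid fills a bounded open set $\Omega(t)$ at time $t$. We write $\cD=\bigcup_t\{t\}\times\Omega(t)$, we denote by $\partial\cD$ its lateral boundary, and we extend $\cT$ by zero outside $\cD$. The free boundary Einstein--Euler system is
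\begin{equation}\label{EE}
\left\{\begin{array}{ll}
\Ric(g)-\frac12R(g)\,g=\cT &\text{in the whole spacetime},\\[1mm]
\dive_g\cT=0,\quad g(u,u)=-1,\quad \sigma>0\quad &\text{in }\cD,\\[1mm]
\sigma=0,\quad u\text{ is tangent to }\partial\cD &\text{on }\partial\cD,\\[1mm]
d\sigma\ne0 &\text{on }\partial\cD.
\end{array}\right.
\end{equation}
The last line is the Taylor sign condition for a liquid and the physical vacuum condition for a gas. Our metrics are of class $C^{1,1}$. Hence the first equation holds both almost everywhere and in distributions, and the boundary carries no surface layer.

A spacelike slice with future unit normal $N$ inherits a metric $\gamma$ and a second fundamental form $K=-\frac12\mathrm{Lie}_N\gamma$. The energy density $\mu=\cT(N,N)$ and the momentum density $J=-\cT(N,\cdot)$ satisfy the constraint equations
\begin{equation}\label{constraints}
(\mu,J)=\cC(\gamma,K):=\Big(\tfrac12\big(R(\gamma)+(\tr K)^2-|K|^2\big),\ \dive K-d\tr K\Big).
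\end{equation}
By Lemma \ref{algebra}, a pair $(\mu,J)$ comes from a fluid with $\sigma>0$ if and only if
\begin{equation}\label{adm}
\mu>m(|J|_\gamma),\qquad\text{where}\quad m(j)=\frac{\rho_0}{2}+\sqrt{\frac{\rho_0^2}{4}+j^2}.
\end{equation}

Dynamical fluid bodies without symmetry were constructed by Rendall \cite{Re}; their surface is in free fall, so the last condition in \eqref{EE} fails. Spherically symmetric liquids and gases were studied in \cite{KE} and \cite{Mak}, and elastic bodies in \cite{AOS}. Local well-posedness of \eqref{EE} for a liquid ball was proved by Miao and Shahshahani \cite{MS} and by Hao, Huo and Miao \cite{HHM}. For a relativistic gas with a physical vacuum boundary on Minkowski space we refer to \cite{DIT} and \cite{DHL}. In all these works the boundary is embedded.

Splash singularities were discovered for water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG}. Coutand and Shkoller \cite{CS} treated the three-dimensional Euler equations, and they explained how their method extends to other one-phase problems, including gases. These proofs use that there is nothing between the two sheets, so that neither of them feels the other. When the gap is not empty, the answer depends on what fills it. A second incompressible fluid prevents the splash \cite{FIL}. With a vacuum magnetic field, planar splashes were recently constructed by C\'ordoba, Enciso and Hernandez \cite{CEH}.

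In \eqref{EE} the gap is filled by the metric, which is an unknown and has limited regularity across each sheet. At a contact point no timelike vector is tangent to both sheets. Therefore the Lagrangian coordinates used in \cite{MS} and \cite{HHM}, which are extended to the vacuum region, must degenerate. If we leave aside spherical symmetry, where Birkhoff's theorem decouples concentric bodies, to our knowledge no solution of \eqref{EE} was known to reach a contact. We construct such solutions for the following class of final configurations.

\begin{definition}\label{splash}
An open set $\Omega\subset\R^3$ is a splash domain if $\Omega=\iota(\operatorname{int}B)$, where
\begin{enumerate}
\item $B\subset\R^3$ is a compact domain with real analytic boundary, not necessarily connected;
\item $\iota$ is an analytic local diffeomorphism from a neighborhood of $B$ into $\R^3$;
\item $\iota$ is injective on $\operatorname{int}B$, but not on $B$.
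\end{enumerate}
Two points $b\neq b'$ of $B$ with $\iota(b)=\iota(b')$ form a contact pair.
\end{definition}

Two tangent balls form a splash domain. A connected example is the image of the ball $|b|<\pi$ under $\iota(b)=(e^{b_1}\cos b_2,e^{b_1}\sin b_2,b_3)$. Contact along a curve is also allowed.

Since $\iota$ is an open map, contact pairs lie in $\partial B$, and $\partial\Omega=\iota(\partial B)$. We identify $\Omega$ with $\operatorname{int}B$. We denote by $r$ the signed distance to $\partial B$, positive in $\operatorname{int} B$, for the pull-back by $\iota$ of the Euclidean metric $\gamma_E$. We fix $r_0>0$ such that $\{|r|<3r_0\}$ is an analytic tubular neighborhood of $\partial B$. Asymptotic flatness is expressed by a weighted space $\cX$ of type $W^{2,q}\times W^{1,q}$, with $q>3$, see Appendix \ref{appendix}.

\begin{definition}\label{state}
A fluid state on $\Omega$ is a pair $(\gamma,K)\in\cX$ such that $(\mu,J)=\cC(\gamma,K)$ vanishes almost everywhere outside $\Omega$, is bounded and continuous in $\Omega$, and satisfies \eqref{adm} there.
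\end{definition}

Examples are given in Lemma \ref{examples}. Our main result is Theorem \ref{main}. It states that \emph{every fluid state on a splash domain $\Omega$ is a limit in $\cX$ of final states of solutions of \eqref{EE} whose boundary is embedded for $t<0$ and which satisfy $\Omega(0)=\Omega$.} In particular, two separate stars can collide, with any subluminal velocities of approach at the contact point.

This is an existence theorem. As in \cite{CCFGG} and \cite{CS}, the time interval is short and the sheets start close to each other. The solutions are irrotational in a thin layer along the boundary, although not in the bulk. We do not prove stability under Sobolev perturbations.

From \cite{CCFGG} and \cite{CS} we take the ideas of starting at the splash time and of separating the sheets by a non-injective parametrization. The continuation of a given exterior field into a fluid by the Cauchy--Kovalevskaya theorem was used by Roos \cite{Ro} for stationary axisymmetric fields. The construction has the following steps.
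\begin{itemize}
\item We approximate the given state by data which are vacuum and analytic near $\partial\Omega$. Their vacuum development $\bar g$ is the exterior of our solution. It extends smoothly through the contact points, so no estimate in the gap is needed.
\item We lift $\bar g$ by $\iota$ and we choose the world tube of $\partial B$. We give it a velocity which closes the gap and an acceleration which points towards the vacuum.
\item We solve \eqref{EE} from the world tube inwards, with the distance as evolution variable. This gives an exact solution in a thin layer.
\item We cut off the data of the layer at $t=0$. This may destroy \eqref{adm}, and we restore it by a small conformal change supported in $\Omega$.
\item We evolve the interior by the ordinary Cauchy problem. By local uniqueness it fits the layer for a short time, and for $t<0$ the map $\iota$ is injective on the body.
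\end{itemize}

\subsection{Outline of the paper}
In Section \ref{sec:2} we prove, by a fixed point argument, the existence of a fluid layer along a timelike hypersurface of an analytic vacuum spacetime. In Section \ref{sec:3} we describe the data at the splash time and we prove the approximation result on which they rest. In Section \ref{sec:4} we complete the construction of these data and we obtain the splash. The function spaces and the quoted results are collected in Appendix \ref{appendix}.

\section{Local existence for the system in Gaussian coordinates}\label{sec:2}

Let $\bar g$ be an analytic vacuum metric, and let $\Sigma$ be an embedded analytic timelike hypersurface with a chosen side. We denote by $x$ the signed distance to $\Sigma$, positive on that side, and by $y\in\R^3$ local analytic coordinates on $\Sigma$. Then
\[
\bar g=dx^2+\bar h(x),\qquad h_0:=\bar h(0),\qquad h_1:=\partial_x\bar h(0),
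\]
where each $\bar h(x)$ is a Lorentzian metric. Let $\phi_0$ be an analytic function on $\Sigma$ whose $h_0$-gradient $U$ is future directed and satisfies
\begin{equation}\label{bdata}
h_0(U,U)=-1,\qquad s_0:=h_1(U,U)>0 .
\end{equation}

For $x>0$ we look for an irrotational solution
\begin{equation}\label{ansatz}
g=dx^2+h(x),\qquad \sigma=-1-g(\nabla\phi,\nabla\phi),\qquad u=\frac{\nabla\phi}{\sqrt{1+\sigma}} .
\end{equation}
By \eqref{eos} we have $\cT=2P'(\sigma)\,d\phi\otimes d\phi+P(\sigma)g$, and therefore
\begin{equation}\label{divT}
\dive_g\cT=2\dive_g\big(P'(\sigma)\nabla\phi\big)\,d\phi .
\end{equation}
The Einstein equations read $\Ric(g)=S$, where
\[
S=2P'(\sigma)\,d\phi\otimes d\phi+\big((1+\sigma)P'(\sigma)-P(\sigma)\big)g .
\]
Moreover \eqref{hyp} gives $P''/P'=n/\sigma+\ell(\sigma)$, with $\ell$ analytic near $0$.

A prime on $h$, $\phi$ or $\sigma$ stands for $\partial_x$, and $D$ stands for differentiation in $y$. We impose the tangential part of $\Ric(g)=S$ and the vanishing of \eqref{divT}. This gives
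\begin{equation}\label{side}
\left\{\begin{array}{l}
h''=2\Ric(h)+h'h^{-1}h'-\frac12(\tr_hh')\,h'-2S_{\rm tan},\\[2mm]
\displaystyle\phi''+\tfrac12(\tr_hh')\phi'+\Box_h\phi+\Big(\frac n\sigma+\ell(\sigma)\Big)\big(\phi'\sigma'+h^{-1}(D\phi,D\sigma)\big)=0,\\[3mm]
h=h_0,\quad h'=h_1,\quad \phi=\phi_0,\quad\phi'=0\qquad\text{at }x=0 .
\end{array}\right.
\end{equation}
By \eqref{bdata}, $\sigma$ vanishes at $x=0$. For a gas the second equation is thus singular, and $S$ behaves like $x^n$.

For this reason we work in the class $\cO_n$ of functions which, near each point of $\Sigma$, have the form $w(y,x,x^n)$ with $w(y,x,z)$ analytic near $x=z=0$. When $n=0$ the variable $z$ is omitted, here and below. A function in $\cO_n$ has a unique convergent expansion $\sum_\lambda w_\lambda(y)x^\lambda$, where $\lambda$ runs through the discrete set $\{j+nk:\ j,k=0,1,\dots\}$. The class is preserved by $D$, by $x\partial_x$, by analytic composition, and by the operators
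\[
A_1w=\frac1x\int_0^xw(x')\,dx',\qquad A_2w=\frac1{x^2}\int_0^x(x-x')\,w(x')\,dx' .
\]
These multiply $x^\lambda$ by $\frac1{\lambda+1}$ and by $\frac1{(\lambda+1)(\lambda+2)}$, respectively.

\subsection{Fixed point formulation of \eqref{side}}\label{sec:reduction}
Our unknown is $Z=(F,H)=(\phi'',h'')$. We denote by $V=V[Z]$ the list of the quantities
\[
xA_1Z,\quad xDA_1Z,\quad xA_2Z,\quad xDA_2Z,\quad xD^2A_2Z .
\]
The conditions at $x=0$ give
\begin{equation}\label{subst}
\begin{aligned}
\phi&=\phi_0+x\,(xA_2F),&\qquad \phi'&=xA_1F,\\
h&=h_0+x\,(h_1+xA_2H),& h'&=h_1+xA_1H .
\end{aligned}
\end{equation}
We call an expression \emph{regular} if it is an analytic function of $(y,x,z,V,Z,A_1Z)$, regarded as independent variables, near the set $\{x=z=0,\ V=0\}$. We write $\equiv$ for equality on this set.

By \eqref{subst}, the quantities $h,Dh,D^2h,h',D\phi,D^2\phi,\phi',D\phi'$ are regular, and each of them is $\equiv$ to a function of $y$. We represent $\phi'$ as the product of the variables $x$ and $A_1F$. Then
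\[
\sigma=-1-(\phi')^2-h^{-1}(D\phi,D\phi),\qquad D\sigma=-2\phi'D\phi'-D\big(h^{-1}(D\phi,D\phi)\big)
\]
are regular. Since $h_0^{-1}(D\phi_0,D\phi_0)=-1$, they vanish at $x=0$ for all values of the other variables. Dividing by $x$ we obtain regular expressions $s$ and $\hat s$ with
\begin{equation}\label{sigma}
\sigma=xs,\qquad D\sigma=x\hat s,\qquad s\equiv s_0,\qquad \hat s\equiv Ds_0 .
\end{equation}
In addition
\[
\sigma'=-2\phi'F+h'(h^{-1}D\phi,h^{-1}D\phi)-2h^{-1}(D\phi,D\phi')\equiv s_0 .
\]
Since $s_0>0$, the expressions $1/s$ and $\sigma^n=zs^n$ are regular, and so is $S_{\rm tan}$. The singular term in \eqref{side} is regular too:
\[
\frac n\sigma\big(\phi'\sigma'+h^{-1}(D\phi,D\sigma)\big)
=n\,\frac{\sigma'}{s}\,A_1F+n\,\frac{h^{-1}(D\phi,\hat s)}{s}
\equiv nA_1F+n\,\frac{U(s_0)}{s_0}.
\]
We conclude that, in the class $\cO_n$, the system \eqref{side} is equivalent to
\begin{equation}\label{fuchs}
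(I+MA_1)Z=Z^0(y)+\cN\big(y,x,x^n,V[Z],Z,A_1Z\big),
\end{equation}
where $M=\operatorname{diag}(n,0,\dots,0)$, the function $Z^0$ is analytic, and $\cN$ is regular with $\cN\equiv0$. We can now state the main result of this section.

\begin{theorem}\label{layer}
Assume \eqref{hyp} and \eqref{bdata}. Then \eqref{side} has a solution with $\phi'',h''\in\cO_n$ in a neighborhood of $\Sigma$ in $\{x\ge0\}$. The fields \eqref{ansatz} solve the Einstein--Euler equations for $x>0$. The fields $\sigma$ and $u$ are $C^1$ up to $\Sigma$, where
\[
\sigma=0,\qquad\sigma'=s_0>0,\qquad u=U .
\]
Moreover, locally uniformly on $\Sigma$,
\begin{equation}\label{match}
|\partial^\alpha(g-\bar g)|\le Cx^{2-|\alpha|},\qquad|\alpha|\le2 .
\end{equation}
The extension of $g-\bar g$ by zero to $x<0$ is of class $C^{1,1}$, and of class $C^2$ if $n>0$.
\end{theorem}

The theorem follows from the next proposition. This is a Fuchsian Cauchy--Kovalevskaya theorem, in the spirit of \cite{BG} and \cite{GT}. We give the proof because in \eqref{fuchs} one power of $x$ has to compensate two tangential derivatives.

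\begin{proposition}\label{fixed}
Near every point of $\Sigma$, equation \eqref{fuchs} has a unique solution $Z\in\cO_n$.
\end{proposition}

\subsection{Proof of Proposition \ref{fixed}}
We work near $y=0$. For $0<a,\eta\le1$ and for a power series $w=\sum w_{\alpha jk}\,y^\alpha x^jz^k$ we set
\[
\|w\|=\sum|w_{\alpha jk}|\,a^{|\alpha|}\eta^{j+k}\binom{|\alpha|+2j}{2j}^{-1}.
\]
For vectors we take the maximum over the components. The inequality
\[
\binom{i+i'+l+l'}{l+l'}\ge\binom{i+l}{l}\binom{i'+l'}{l'}
\]
shows that the series of finite norm form a Banach algebra. They converge for $|y_i|<a/2$, $|x|<\eta/4$, $|z|<\eta$. We have $\|y_i\|=a$ and $\|x\|=\|z\|=\eta$.

We let $A_1$ and $A_2$ act on $x^jz^k$ as they do on $x^{j+nk}$. Then $A_1$, $A_2$ and $(I+MA_1)^{-1}$ have norm at most $1$. Consider a monomial $y^\alpha x^jz^k$ with $|\alpha|=i$. If $i\ge1$, the operators $xDA_1$ and $xDA_2$ multiply its norm by at most
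\[
\frac\eta a\cdot\frac{i}{j+1}\cdot\frac{(2j+2)(2j+1)}{i\,(i+2j+1)}\le\frac{2\eta}{a}.
\]
If $i\ge2$, the operator $xD^2A_2$ multiplies its norm by at most
\[
\frac\eta{a^2}\cdot\frac{i(i-1)}{(j+1)(j+2)}\cdot\frac{(2j+2)(2j+1)}{i(i-1)}\le\frac{4\eta}{a^2}.
\]
In both formulas the last factor is the ratio of the binomial weights. For smaller $i$ the monomial is annihilated. Hence
\begin{equation}\label{Vest}
\|V[Z]\|\le4\eta a^{-2}\|Z\| .
\end{equation}

Let $Z_*=(I+M)^{-1}Z^0$. Since $A_1Z_*=Z_*$, it suffices to find a fixed point of
\begin{equation}\label{map}
Z\longmapsto Z_*+(I+MA_1)^{-1}\cN\big(y,x,z,V[Z],Z,A_1Z\big).
\end{equation}
Choose $\theta>0$ such that the Taylor series of $\cN$ at $(0,0,0,0,Z_*(0),Z_*(0))$ converges absolutely on the polydisc of radius $3\theta$. Then fix $a\le\theta$ such that $\|Z_*-Z_*(0)\|\le\theta$. This norm does not depend on $\eta$.

On the ball $\|Z-Z_*\|\le\theta$, the arguments $Z-Z_*(0)$ and $A_1Z-Z_*(0)$ have norm at most $2\theta$. Because $\cN\equiv0$, every monomial of the Taylor series contains $x$, $z$ or a component of $V$. By \eqref{Vest}, for small $\eta$ the last term in \eqref{map} therefore has norm and Lipschitz constant at most $C\eta$ on the ball, with $C$ independent of $\eta$. So \eqref{map} is a contraction of the ball when $\eta$ is small. Setting $z=x^n$ in its fixed point we get a solution.

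Suppose that two solutions differ, and let $w_\lambda(y)x^\lambda$ be the first nonzero term of their difference. Since $\cN\equiv0$, the difference of the right-hand sides of \eqref{fuchs} contains only exponents larger than $\lambda$. Hence $(I+\frac{M}{\lambda+1})w_\lambda=0$, which is a contradiction.\qed

\subsection{Proof of Theorem \ref{layer}}
The system \eqref{side} does not depend on the coordinates $y$. By uniqueness, the local solutions fit together in a neighborhood of $\Sigma$. The statements on $\sigma$ and $u$ follow from \eqref{subst} and \eqref{sigma}. In particular $\sigma>0$ for small $x>0$.

We have $h-\bar h=x^2A_2(H-\bar h'')$, which gives \eqref{match}. If $n>0$, then $S=0$ at $x=0$. The first equation of \eqref{side} then gives $H=\bar h''$ at $x=0$, so the second derivatives of $h-\bar h$ tend to zero as $x\to0$.

It remains to prove that $E=\Ric(g)-\frac12R(g)g-\cT$ vanishes. Let $E_0=E(\partial_x,\partial_x)$, and let $E_1$ be the tangential part of $E(\partial_x,\cdot)$. Since $\Ric(g)-S$ has zero tangential part, $E_{\rm tan}=-E_0h$. By \eqref{divT} and the Bianchi identity, $\dive_gE=0$ for $x>0$. This means that
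\begin{equation}\label{bianchi}
\left\{\begin{array}{l}
\partial_xE_0+(\tr_hh')E_0+\dive_hE_1=0,\\[1mm]
\partial_xE_1+\frac12(\tr_hh')E_1-DE_0=0 .
\end{array}\right.
\end{equation}
By the Gauss and Codazzi equations, $E_0$ and $E_1$ involve only $h,h',D\phi,\phi'$ and their tangential derivatives, so they belong to $\cO_n$. At $x=0$ their geometric parts are those of $\bar g$, which vanish. Their matter parts are $2P'(\phi')^2+P$ and $2P'\phi'D\phi$, which also vanish there.

Thus the first nonzero term of $(E_0,E_1)$, if there is one, has an exponent $\lambda>0$. Its $x$-derivative is a nonzero term of order $x^{\lambda-1}$ in \eqref{bianchi}, and all the other terms have higher order. This is impossible, so $E=0$.\qed

\section{Approximation results for \eqref{constraints}}\label{sec:3}

From now on $\Omega$ is a splash domain, $(\gamma_*,K_*)$ is a fluid state on $\Omega$, and $(\mu_*,J_*)=\cC(\gamma_*,K_*)$. For $b\in\partial B$ we denote by $\nu_b$ the outward Euclidean unit normal, at $\iota(b)$, of the sheet through $b$.

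If there are finitely many contact pairs, we may also prescribe a vector $v_b\in\R^3$, attached to $\iota(b)$, for each point $b$ of a contact pair. We require that the velocities are subluminal and that the sheets approach each other:
\begin{equation}\label{velocities}
\gamma_*(v_b,v_b)<1,\qquad v_b\cdot\nu_b+v_{b'}\cdot\nu_{b'}>0\quad\text{for every contact pair }(b,b').
\end{equation}
The data at the splash time are provided by the following theorem.

\begin{theorem}\label{data}
For every $\varepsilon>0$ there exist a fluid state $(\gamma,K)$ on $\Omega$, a metric $\bar g$, an analytic function $\beta$ on $\partial B$, and constants $\delta,\Lambda>0$ with the following properties.
\begin{enumerate}
\item The pair $(\gamma,K)$ is smooth in $\Omega$, and $\|(\gamma-\gamma_*,K-K_*)\|_{\cX}<\varepsilon$.
\item The metric $\bar g=-dt^2+\bar\gamma(t)$ is smooth and vacuum in a neighborhood of $\{0\}\times(\R^3\setminus\iota\{r>\delta\})$, and it is analytic near $\{0\}\times\partial\Omega$. It induces $(\gamma,K)$ on $\{0\}\times(\R^3\setminus\Omega)$.
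\item Extend $\beta$ as a constant along the normals, and set
\begin{equation}\label{tube}
\varrho=r+\beta t+\tfrac12\Lambda t^2 .
\end{equation}
Near $\{0\}\times\partial B$, the hypersurface $\Sigma=\{\varrho=0\}$ is timelike for the lifted metric $(\mathrm{id}\times\iota)^*\bar g$. It carries a function $\phi_0$ which satisfies \eqref{bdata} for the side $\varrho>0$. The solution given by Theorem \ref{layer} induces $(\gamma,K)$ on $\{t=0,\ 0<r<\delta/2\}$.
\item We have $\beta(b)+\beta(b')>0$ for every contact pair. If vectors $v_b$ are prescribed, then $U(0,b)$ is a multiple of $\partial_t+v_b$.
\end{enumerate}
\end{theorem}

The proof is given in Section \ref{sec:4}. Its starting point is the next proposition, in which we remove the matter from a neighborhood of the boundary.

\begin{proposition}\label{background}
For all small $d>0$ there exists a smooth pair $(\bar\gamma,\bar K)\in\cX$, analytic near $\partial\Omega$, such that
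\begin{enumerate}
\item $(\bar\gamma,\bar K)\to(\gamma_*,K_*)$ in $\cX$ as $d\to0$;
\item $(\bar\mu,\bar J)=\cC(\bar\gamma,\bar K)$ is supported in $\iota\{r\ge d\}$ and is bounded uniformly in $d$;
\item $|\bar\mu-\mu_*|+|\bar J-J_*|\le d$ on $\{r\ge2d\}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{background}}
We follow the scheme of the density theorem of Corvino and Schoen \cite{CSc}. It rests on two lemmas about the linearization
\[
\cL=d\cC(\gamma_*,K_*):W^{2,q}_{-\tau}\times W^{1,q}_{-1-\tau}\longrightarrow\cY=L^q_{-2-\tau}.
\]
We write $\LL_\gamma Y=\mathrm{Lie}_Y\gamma-\frac23(\dive_\gamma Y)\gamma$.

\begin{lemma}\label{fredholm}
The operator $(f,Y)\mapsto\cL(f\gamma_*,\LL_{\gamma_*}Y)$ is Fredholm from $W^{2,q}_{-\tau}$ to $\cY$.
\end{lemma}

\begin{proof}
It differs from $(-\Delta_{\gamma_*}f,\ \dive_{\gamma_*}\LL_{\gamma_*}Y)$ by first order terms with coefficients in $W^{1,q}_{-1-\tau}$ and by zeroth order terms with coefficients in $L^q_{-2-\tau}$. So Lemma \ref{elliptic} applies.
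\end{proof}

The second lemma is due to Bartnik \cite{Ba} for $H^2\times H^1$ data. We adapt his argument to our spaces.

\begin{lemma}\label{onto}
The operator $\cL$ is surjective.
\end{lemma}

\begin{proof}
By Lemma \ref{fredholm} the range is closed. Let $\xi=(\xi_0,\xi_1)\in L^{q'}_{\tau-1}$ annihilate it. Here $\xi_0$ is a function, $\xi_1$ is a one-form, and $q'$ is the exponent dual to $q$. Varying $K$ and then $\gamma$, we find in the sense of distributions
\begin{align*}
\operatorname{sym}\nabla\xi_1&=-\xi_0K_*,\\
\nabla^2\xi_0&=(\Ric(\gamma_*)+K_*\star K_*)\star\xi_0+K_*\star\nabla\xi_1+\nabla K_*\star\xi_1,
\end{align*}
where $\star$ denotes sums of contractions with the metric. Every second derivative of a one-form is a combination of first derivatives of its symmetrized gradient. Hence all the second derivatives of $\xi$ satisfy equations of the form
\begin{equation}\label{kid}
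\partial^2\xi=\partial(c_1\xi)+c_0\xi,\qquad c_1\in W^{1,q}_{-1-\tau},\quad c_0\in L^q_{-2-\tau}.
\end{equation}

We first improve the regularity, using the equation for $\Delta\xi$ contained in \eqref{kid}. If $\xi\in L^s_{\rm loc}$ with $s\ge q'$, then $c_1\xi\in L^s_{\rm loc}$ and $c_0\xi\in L^{s_1}_{\rm loc}$, where $1/s_1=1/s+1/q\le1$. Since $q>3$, the estimates for Riesz potentials give $\xi\in L^{s_2}_{\rm loc}$ whenever $1/s_2>1/s-1/3$. After finitely many steps $\xi$ is locally bounded. The Calder\'on--Zygmund estimates then give $\xi\in W^{1,q}_{\rm loc}$, and finally $\xi\in W^{2,q}_{\rm loc}\subset C^1$.

On large dyadic annuli, rescaled to unit size, the coefficients are uniformly bounded in $W^{1,q}\times L^q$. So these estimates are uniform, and for large $R$
\[
Q(R)=\sup_{|X|\ge R}|X|^{1-\tau}\big(|\xi|+|X||\partial\xi|\big)<\infty .
\]
By \eqref{kid} and Morrey's inequality, the oscillation of $\partial\xi$ on $\{R'\le|X|\le2R'\}$ is at most $CQ(R)(R')^{-2}$ for $R'\ge R$. Both $\xi$ and $\partial\xi$ tend to zero at infinity. Summing over the annuli and integrating, we get $|\xi|+|X||\partial\xi|\le CQ(R)|X|^{-1}$ for $|X|\ge R$. Thus $Q(R)\le CR^{-\tau}Q(R)$, and $\xi$ vanishes near infinity.

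Suppose now that $\xi$ and $\partial\xi$ vanish at a point. On a small ball of radius $R$ about it, \eqref{kid} and Morrey's inequality give
\[
\sup(|\xi|+|\partial\xi|)\le CR^{1-3/q}\sup(|\xi|+|\partial\xi|).
\]
So the nonempty closed set $\{\xi=0,\ \partial\xi=0\}$ is also open, and $\xi=0$.
\end{proof}

We can now prove the proposition. Let $\mathcal P$ be the space of smooth, compactly supported symmetric tensors which are polynomial in a neighborhood of $\overline\Omega$. By the Weierstrass theorem, $\mathcal P$ is dense in our weighted spaces. By the two lemmas there is a finite dimensional space $\mathcal E\subset\mathcal P\times\mathcal P$ such that $\cL\mathcal E$ complements the range of the operator in Lemma \ref{fredholm}.

For $(\gamma^\circ,K^\circ)$ near $(\gamma_*,K_*)$, and $(\bar\mu,\bar J)$ near $(\mu_*,J_*)$ in $\cY$, consider the equation
\begin{equation}\label{ift}
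\cC\big(e^f(\gamma^\circ+k),\ K^\circ+\LL_{\gamma^\circ}Y+l\big)=(\bar\mu,\bar J),
\end{equation}
with unknowns $(f,Y)\in W^{2,q}_{-\tau}$ and $(k,l)\in\mathcal E$. At the base point, the derivative with respect to the unknowns is surjective and has finite dimensional kernel. By the implicit function theorem, \eqref{ift} has a solution which tends to zero as $(\gamma^\circ,K^\circ,\bar\mu,\bar J)\to(\gamma_*,K_*,\mu_*,J_*)$.

Cutting off and mollifying $(\mu_*,J_*)$, we choose a smooth $(\bar\mu,\bar J)$ which satisfies (2) and (3). It converges to $(\mu_*,J_*)$ in $\cY$. We also choose $\gamma^\circ-\gamma_E$ and $K^\circ$ in $\mathcal P$, with $(\gamma^\circ,K^\circ)$ within distance $d$ of $(\gamma_*,K_*)$. Let $(\bar\gamma,\bar K)$ be the argument of $\cC$ in \eqref{ift}. Then (1) holds.

Once $(k,l)$ is fixed, \eqref{ift} is a second order system for $(f,Y)$ with smooth coefficients. It is elliptic because $k$ is small. Near $\partial\Omega$ its coefficients are analytic and its right-hand side vanishes. By Lemma \ref{morrey}, the pair $(f,Y)$ is smooth, and it is analytic near $\partial\Omega$. The same is then true of $(\bar\gamma,\bar K)$.\qed

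\section{Proof of Theorem \ref{data} and formation of the splash}\label{sec:4}

\subsection{Proof of Theorem \ref{data}}
We choose first $d$ and then $\delta\ll d$. Constants denoted by $C$ depend on neither of them, and constants denoted by $C_d$ do not depend on $\delta$.

\medskip
\noindent\textbf{The exterior.}
The data of Proposition \ref{background} are vacuum on $\R^3\setminus\iota\{r\ge d\}$. Let $\bar g=-dt^2+\bar\gamma(t)$ be their vacuum development on this set, written in Gaussian coordinates. By Lemma \ref{cauchy} it is analytic near $\{0\}\times\partial\Omega$. We lift it by $\mathrm{id}\times\iota$ to a neighborhood of $\{0\}\times\partial B$, where the sheets are disjoint.

\medskip
\noindent\textbf{The world tube.}
Let $\bar\nu$ be the outward $\bar\gamma$-unit normal of $\partial B$. For analytic functions $\psi$ and $w$ on $\partial B$ we define the unit timelike vector field
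\[
U=\nabla^{\partial B}\psi+w\,\bar\nu+\sqrt{1+|\nabla^{\partial B}\psi|^2+w^2}\;\partial_t
\]
along $\{0\}\times\partial B$, and we set $\beta=-U(r)/U(t)$.

If no velocities are prescribed, we take $\psi=0$ and $w=1$, so that $\beta>0$. Otherwise, $\bar\gamma(v_b,v_b)<1$ for small $d$. By polynomial interpolation we then choose $\psi$ and $w$ such that $U(0,b)$ is a multiple of $\partial_t+v_b$ at each of the finitely many points $b$. This gives $\beta(b)=v_b\cdot\nu_b$. In both cases (4) holds.

For every $\Lambda$, the tangent space of $\Sigma=\{\varrho=0\}$ at $t=0$ is spanned by $T\partial B$ and $U$. Hence $\Sigma$ is timelike near $t=0$. On $T\Sigma$ we have $h_1=2\bar\nabla^2\varrho/|\bar\nabla\varrho|$. At $t=0$ this gives
\[
h_1(U,U)=\frac{2}{|\bar\nabla(r+\beta t)|}\Big(\bar\nabla^2(r+\beta t)(U,U)+\Lambda\,U(t)^2\Big).
\]
We fix $\Lambda$ so large that this is positive on $\partial B$.

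Next we solve the eikonal equation $h_0^{-1}(D\phi_0,D\phi_0)=-1$ on $\Sigma$, prescribing the value $\psi$ and the gradient $U$ at $t=0$. These data are compatible, and they are non-characteristic since $U(t)>0$. The method of characteristics gives an analytic solution, and \eqref{bdata} holds near $t=0$. So Theorem \ref{layer} applies.

\medskip
\noindent\textbf{The cut-off.}
Let $(\gamma^L,K^L)$ be the data induced by the layer on $t=0$, for small $r>0$. There $x$ and $r$ are comparable, so \eqref{match} gives
\begin{equation}\label{Ldata}
\begin{aligned}
|\partial^\alpha(\gamma^L-\bar\gamma)|&\le C_d\,r^{2-|\alpha|},\qquad|\alpha|\le2,\\
|\partial^\alpha(K^L-\bar K)|&\le C_d\,r^{1-|\alpha|},\qquad|\alpha|\le1 .
\end{aligned}
\end{equation}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We set
\[
(\gamma^\delta,K^\delta)=(\bar\gamma,\bar K)+\chi(r/\delta)\,(\gamma^L-\bar\gamma,\ K^L-\bar K)\quad\text{in }\Omega,
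\]
and $(\gamma^\delta,K^\delta)=(\bar\gamma,\bar K)$ outside $\Omega$. The added term satisfies the bounds \eqref{Ldata} uniformly in $\delta$, and it is supported in $\{0\le r\le2\delta\}$. Hence its norm in $\cX$ is at most $C_d\,\delta^{1/q}$.

Let $(\mu^\delta,J^\delta)=\cC(\gamma^\delta,K^\delta)$. We measure the failure of \eqref{adm} by
\[
\Theta=m\big(|J^\delta|_{\gamma^\delta}\big)-\mu^\delta .
\]
The corresponding function $\Theta_*$ of $(\gamma_*,K_*)$ is negative in $\Omega$. By compactness, $\Theta_*\le-2\theta$ on $\{r\ge r_0\}$ for some $\theta>0$. We have
\begin{equation}\label{defect}
\left\{\begin{array}{ll}
\Theta<0&\text{for }0<r\le\delta,\\
\Theta\le C_d&\text{for }\delta\le r\le2\delta,\\
\Theta\le C&\text{for }2\delta\le r\le2d,\\
\Theta\le\Theta_*+o(1)\quad&\text{for }r\ge2d,\text{ uniformly as }d\to0 .
\end{array}\right.
\end{equation}
The first line holds by Lemma \ref{algebra}, because the layer is a fluid with $\sigma>0$. The second line follows from \eqref{Ldata}, and the last two follow from Proposition \ref{background}.

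Let $\eta>0$ be small. Choosing $d$ and then $\delta$, we can arrange that $(\gamma^\delta,K^\delta)$ is within distance $\eta$ of $(\gamma_*,K_*)$, and that $\Theta\le-\theta$ on $\{r\ge r_0\}$. By \eqref{defect} we can also arrange that there is a smooth function $\kappa\ge0$ on $[0,2r_0]$ with
\begin{equation}\label{kappa}
\kappa=0\ \text{ on }[0,\delta/2],\qquad\Theta<\kappa(r)\ \text{ for }0<r\le r_0,\qquad\|\kappa\|_{L^q}\le\eta .
\end{equation}

\medskip
\noindent\textbf{The conformal correction.}
We now restore \eqref{adm}. Conformal changes were used to improve an energy condition by Schoen and Yau \cite{SY}. Here the change has to vanish near the boundary. We set
\[
(\gamma,K)=(e^{2f}\gamma^\delta,\ e^fK^\delta),\qquad f=-\Phi(r)\ \text{ in }\Omega,\qquad f=0\ \text{ outside }\Omega .
\]
The function $\Phi$ will be smooth, zero on $[0,\delta/2]$, constant on $[2r_0,\infty)$, and it will satisfy $0\le\Phi'\le1$. For $(\mu,J)=\cC(\gamma,K)$ we have
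\begin{align*}
\mu&=e^{-2f}\big(\mu^\delta-2\Delta f-|\nabla f|^2\big),\\
|J|_\gamma&=e^{-2f}\,\big|J^\delta+2K^\delta(\nabla f,\cdot)\big|,
\end{align*}
where the right-hand sides are computed with $\gamma^\delta$. The function $m$ is $1$-Lipschitz, and $m(\lambda j)\le\lambda m(j)$ for $\lambda\ge1$. Since $f\le0$, we deduce
\begin{equation}\label{gain}
\begin{split}
e^{2f}\big(m(|J|_\gamma)-\mu\big)&\le\Theta+2\Delta f+|\nabla f|^2+2|K^\delta||\nabla f|\\
&\le\Theta-2|\nabla r|^2\,(\Phi''-C_0\Phi').
\end{split}
\end{equation}
The space $\cX$ controls the $C^1\times C^0$ norm. So $C_0$ does not depend on $d,\delta,\eta$, and neither does a constant $c>0$ such that $2|\nabla r|^2\ge c$ on $\{0\le r\le2r_0\}$.

Let $\zeta\ge0$ be a fixed smooth function, equal to $1$ on $[0,r_0]$ and to $0$ near $2r_0$. We define
\[
\omega(r)=\frac1c\int_0^re^{C_0(r-r')}\kappa(r')\,dr',\qquad\Phi'=\zeta\omega,\qquad\Phi(0)=0 .
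\]
By \eqref{kappa}, $0\le\omega\le C\eta$ and $\omega=0$ on $[0,\delta/2]$. So $\Phi$ has the announced properties when $\eta$ is small, and
\[
\Phi''-C_0\Phi'=\zeta\kappa/c+\zeta'\omega .
\]
The right-hand side of \eqref{gain} is at most $\Theta-\kappa(r)<0$ for $0<r\le r_0$. For $r\ge r_0$ it is at most $-\theta+C\eta<0$. Hence \eqref{adm} holds in all of $\Omega$.

Finally $f\in C_c^\infty(\Omega)$ and $\|f\|_{W^{2,q}}\le C\eta$. Thus $(\gamma,K)$ is a fluid state, smooth in $\Omega$, within distance $C\eta$ of $(\gamma_*,K_*)$. It equals $(\bar\gamma,\bar K)$ outside $\Omega$, and it equals $(\gamma^L,K^L)$ for $0<r<\delta/2$. The theorem follows by taking $C\eta<\varepsilon$.\qed

\subsection{Formation of the splash}
We use the objects given by Theorem \ref{data}. For small $|t|$ the surface $\{\varrho(t,\cdot)=0\}$ is an analytic graph over $\partial B$, contained in $\{|r|<\delta/16\}$. It bounds a compact domain $B_t$ diffeomorphic to $B=B_0$. We set
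\[
\Omega(t)=\iota(\operatorname{int}B_t).
\]

\begin{lemma}\label{separation}
There exists $T>0$ such that $\iota$ is injective on $B_t$ for $-T<t<0$.
\end{lemma}

\begin{proof}
Otherwise there are negative times $t_k\to0$ and points $b_k\ne b_k'$ of $B_{t_k}$ with $\iota(b_k)=\iota(b_k')$. Along a subsequence they converge to points $b,b'\in B$. These are distinct, because $\iota$ is locally injective. So $(b,b')$ is a contact pair.

The two local inverses of $\iota$ turn $r$ into two signed distance functions $r_1,r_2$ near $\iota(b)$. The sets $\{r_1>0\}$ and $\{r_2>0\}$ are disjoint. If $X$ is close to $\iota(b)$ and $r_1(X)>0$, the open ball of center $X$ and radius $r_1(X)$ lies in $\{r_1>0\}$. Therefore $r_2(X)\le-r_1(X)$. By symmetry, $r_1+r_2\le0$ near $\iota(b)$. For large $k$ we obtain
\[
0\le\varrho(t_k,b_k)+\varrho(t_k,b_k')\le\big(\beta(b_k)+\beta(b_k')\big)t_k+\Lambda t_k^2<0,
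\]
because $\beta(b)+\beta(b')>0$. This is a contradiction.
\end{proof}

We now fill in the body. By Lemma \ref{algebra}, the data $(\gamma,K)$ determine smooth fields $\sigma>0$ and $u$ on $\operatorname{int}B$, and these agree with the fields of the layer for $0<r<\delta/2$. By Lemma \ref{cauchy} the data have a smooth Einstein--Euler development. The same lemma gives an isometry $\Psi$ from a neighborhood of $\{t=0,\ 0<r<\delta/2\}$ in the layer into this development. It fixes the slice and preserves $\sigma$ and $u$.

With a partition of unity we choose a vector field on the development which points to the future side of the slice, and which equals $\Psi_*\partial_t$ near the compact set $\{t=0,\ \delta/8\le r\le\delta/4\}$. For small $T$, its flow defines coordinates $(t,b)\in(-T,T)\times\{r>\delta/8\}$. In these coordinates the development coincides with the layer for $\delta/8<r<\delta/4$. Together they form a smooth solution on
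\[
\widetilde\cD=\{(t,b):\ -T<t\le0,\ b\in\operatorname{int}B_t\},
\]
which satisfies the boundary conditions of \eqref{EE} on $\Sigma$.

By Lemma \ref{separation} and Definition \ref{splash}, the map $\mathrm{id}\times\iota$ is injective on $\widetilde\cD$. We use it to carry the solution to $\cD=\bigcup_{-T<t\le0}\{t\}\times\Omega(t)$. The complement of $\Omega(t)$ lies in $\R^3\setminus\iota\{r>\delta\}$. After decreasing $T$, there is thus a neighborhood $\mathcal M$ of $\{0\}\times\R^3$ in $(-T,0]\times\R^3$, containing $\cD\cup\partial\cD$, such that $\bar g$ is defined on $\mathcal M\setminus\cD$. We put $g=\bar g$ there.

Near a point of $\partial\cD$, the difference $g-\bar g$ is a sum over the sheets through that point of the extensions by zero described in Theorem \ref{layer}. Hence $g$ is of class $C^{1,1}$, or $C^2$ if $n>0$, also at the contact points. The Einstein equations hold off the null set $\partial\cD$, so all of \eqref{EE} is satisfied. We have proved our main result.

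\begin{theorem}\label{main}
Assume \eqref{hyp}. Let $\Omega$ be a splash domain, let $(\gamma_*,K_*)$ be a fluid state on $\Omega$, and let $\varepsilon>0$. Then there exist $T>0$ and a solution $\{g,\sigma,u,\Omega(t)\}$ of \eqref{EE}, in a neighborhood $\mathcal M$ of $\{0\}\times\R^3$ in $(-T,0]\times\R^3$ which contains the fluid region, with the following properties.
\begin{enumerate}
\item For $-T<t<0$, the closure of $\Omega(t)$ is a compact domain diffeomorphic to $B$, with embedded analytic boundary. At the final time $\Omega(0)=\Omega$, and at every contact point the sheets meet with nonzero relative normal velocity.
\item Up to and including $t=0$, the metric is of class $C^{1,1}$, and of class $C^2$ for a gas. The solution is smooth off the free boundary, and $\sigma$ and $u$ are $C^1$ up to each sheet of it.
\item The data $(\gamma,K)$ induced on $t=0$ form a fluid state on $\Omega$, and
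\[
\|(\gamma-\gamma_*,K-K_*)\|_\cX<\varepsilon .
\]
\item If there are finitely many contact pairs, the velocities $u^i/u^0$ of the sheets at the contact points can be any prescribed vectors $v_b$ which satisfy \eqref{velocities}.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem can be read as a statement on the Cauchy problem. Let $\chi_0\in C^\infty_c(\R^3)$ satisfy $0\le\chi_0\le1$ and $\chi_0=1$ near $\overline\Omega$. For small $t_0>0$, the slice $\{t=-t_0\chi_0(X)\}$ is spacelike and asymptotically flat. On it the fluid boundary is embedded, and different bodies are at positive distance. The contact takes place in the future domain of dependence of this slice.
\end{remark}

\begin{remark}
The solution cannot be continued past $t=0$ with $C^1$ sheets. At a contact point, the differentials of the two defining functions are $dr_1+\beta(b)\,dt$ and $-dr_1+\beta(b')\,dt$. Both are positive on a vector with $dt=1$ and $-\beta(b)<dr_1<\beta(b')$. So the two fluid regions would overlap for small $t>0$.
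\end{remark}

\appendix
\section{}\label{appendix}

\subsection{Function spaces}
We fix $3<q<\infty$ and $\frac12<\tau<1$, and we write $\langle X\rangle=(1+|X|^2)^{1/2}$. For $\lambda\in\R$, the space $W^{k,q}_\lambda$ is the completion of $C^\infty_c(\R^3)$ in the norm
\[
\|w\|_{W^{k,q}_\lambda}=\sum_{j\le k}\big\|\langle X\rangle^{j-\lambda-3/q}\,\partial^jw\big\|_{L^q},
\]
and $L^q_\lambda=W^{0,q}_\lambda$. The dual of $L^q_\lambda$ is $L^{q'}_{-3-\lambda}$. We set
\[
\cX=\big\{(\gamma,K):\ \gamma>0,\ \ \gamma-\gamma_E\in W^{2,q}_{-\tau},\ \ K\in W^{1,q}_{-1-\tau}\big\},\qquad\cY=L^q_{-2-\tau},
\]
and we denote by $\|\cdot\|_\cX$ the norm of $W^{2,q}_{-\tau}\times W^{1,q}_{-1-\tau}$. Since $q>3$, this norm controls the $C^1\times C^0$ norm, and $\cC:\cX\to\cY$ is a smooth map. In particular, in Theorem \ref{main} the energy and momentum densities are approximated in $L^q$.

\subsection{Preliminary lemmas}
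We use the following known results. For the first one see \cite{Max}, for the second one \cite{Mo}, and for the third one \cite{CB} and \cite{FR}.

\begin{lemma}\label{elliptic}
Let $\gamma$ be a Riemannian metric with $\gamma-\gamma_E\in W^{2,q}_{-\tau}$. Then $\Delta_\gamma$ and $\dive_\gamma\LL_\gamma$ are Fredholm operators from $W^{2,q}_{-\tau}$ to $L^q_{-2-\tau}$. If $c_1\in W^{1,q}_{-1-\tau}$ and $c_0\in L^q_{-2-\tau}$, then $c_1\partial+c_0$ is compact between these spaces.
\end{lemma}

\begin{lemma}\label{morrey}
A $W^{2,q}_{\rm loc}$ solution of a smooth quasilinear elliptic system of second order in $\R^3$ is smooth. It is analytic on every open set where the system is analytic.
\end{lemma}

\begin{lemma}\label{cauchy}
Consider smooth data which satisfy the constraint equations on a three-dimensional manifold, not necessarily complete. Assume that they are vacuum, or that they describe a barotropic fluid with a smooth equation of state, $\rho+p>0$ and $0<dp/d\rho\le1$.
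\begin{enumerate}
\item The data are induced on a spacelike slice by a smooth solution, defined on both sides of the slice.
\item Any two such solutions are isometric near the slice, by a map which fixes the slice and preserves the time orientation and the fluid variables.
\item If vacuum data are analytic on an open set, the solution is analytic near that set in the Gaussian coordinates of the slice.
\end{enumerate}
\end{lemma}

The last statement follows from the Cauchy--Kovalevskaya theorem in Gaussian coordinates, together with (2).

\subsection{Auxiliary results}
On a slice we write $u=(N+v)/\sqrt{1-|v|^2}$, with $v$ tangent and $|v|<1$. Then
\begin{equation}\label{muJ}
\mu=\frac{\rho+p}{1-|v|^2}-p,\qquad J=(\mu+p)\,v .
\end{equation}

\begin{lemma}\label{algebra}
The map $(\sigma,v)\mapsto(\mu,J)$ is a diffeomorphism from $\{\sigma>0,\ |v|<1\}$ onto the set \eqref{adm}.
\end{lemma}

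\begin{proof}
By \eqref{hyp} we have $\rho'\ge p'>0$, so $\rho\ge p$. Moreover $\rho\to\infty$ as $\sigma\to\infty$, since $P$ is convex. In the image of \eqref{muJ},
\[
\mu-|J|=\frac{\rho+p}{1+|v|}-p>0 .
\]
The inequality $\mu>|J|$ also holds on the set \eqref{adm}. Given $\mu>|J|$, the equations \eqref{muJ} are equivalent to $v=J/(\mu+p)$ and
\[
G(\sigma):=\rho(\sigma)+\frac{|J|^2}{\mu+p(\sigma)}-\mu=0 .
\]
We have $G'\ge p'(1-|J|^2/\mu^2)>0$ and $G\to\infty$. So $G$ has a positive zero if and only if $G(0)=\rho_0+|J|^2/\mu-\mu<0$, which is \eqref{adm}. The zero is unique, and it is smooth in $(\mu,J)$ by the implicit function theorem.
\end{proof}

Finally we recall how the conformal method \cite{Y} produces fluid states.

\begin{lemma}\label{examples}
Let $\Omega$ be a splash domain, and let $\tilde\mu,\tilde J$ be bounded and continuous on $\Omega$, with $\tilde\mu>|\tilde J|$. For a gas there is a conformally flat fluid state on $\Omega$ such that $J$ has the direction of $\tilde J$ and $|J|_\gamma/\mu=|\tilde J|/\tilde\mu$. If $\inf(\tilde\mu-|\tilde J|)>0$, the same holds for a liquid after a dilation by any sufficiently small factor.
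\end{lemma}

\begin{proof}
We extend the sources by zero and we use Euclidean operators. Let $Y$ be the decaying solution of $\dive\LL Y=\tilde J$. Then $\LL Y\in W^{1,q}_{\rm loc}$, and it decays like $|X|^{-2}$. Consider the equation
\[
-8\Delta\varphi=|\LL Y|^2\varphi^{-7}+2\tilde\mu\,\varphi^{-3}.
\]
It has the subsolution $1$ and the supersolution $1+(-8\Delta)^{-1}(|\LL Y|^2+2\tilde\mu)$. Hence it has a solution $\varphi\ge1$ with $\varphi-1\in W^{2,q}_{-\tau}$, see \cite{Max}. The pair $(\gamma,K)=(\varphi^4\gamma_E,\varphi^{-2}\LL Y)$ satisfies $\mu=\varphi^{-8}\tilde\mu$, $J=\varphi^{-6}\tilde J$ and $|J|_\gamma=\varphi^{-8}|\tilde J|$. This proves the first statement.

Replacing $(\gamma,K)$ by $(\gamma(X/\lambda),\lambda^{-1}K(X/\lambda))$ multiplies $\mu$ and $|J|_\gamma$ by $\lambda^{-2}$. Since $m(j)\le\rho_0+j$, the second statement follows for small $\lambda$.
\end{proof}

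\begin{thebibliography}{99}

\bibitem{AOS} L. Andersson, T. A. Oliynyk and B. G. Schmidt, \emph{Dynamical compact elastic bodies in general relativity}, Arch. Ration. Mech. Anal. 220 (2016), 849--887.

\bibitem{BG} M. S. Baouendi and C. Goulaouic, \emph{Cauchy problems with characteristic initial hypersurface}, Comm. Pure Appl. Math. 26 (1973), 455--475.

\bibitem{Ba} R. Bartnik, \emph{Phase space for the Einstein equations}, Comm. Anal. Geom. 13 (2005), 845--885.

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. 178 (2013), 1061--1134.

\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem{CEH} D. C\'ordoba, A. Enciso and M. Hernandez, \emph{Splash-squeeze singularities and analytic breakdown in ideal incompressible MHD}, arXiv:2512.02144.

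\bibitem{CSc} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. 73 (2006), 185--217.

\bibitem{CS} D. Coutand and S. Shkoller, \emph{On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys. 325 (2014), 143--183.

\bibitem{DHL} M. M. Disconzi, Z. Hu and C. Luo, \emph{On a class of global solutions to 3D free-boundary relativistic Euler equations with a physical vacuum boundary}, arXiv:2601.15010.

\bibitem{DIT} M. M. Disconzi, M. Ifrim and D. Tataru, \emph{The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion}, Arch. Ration. Mech. Anal. 245 (2022), 127--182.

\bibitem{FIL} C. Fefferman, A. D. Ionescu and V. Lie, \emph{On the absence of splash singularities in the case of two-fluid interfaces}, Duke Math. J. 165 (2016), 417--462.

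\bibitem{FR} H. Friedrich and A. D. Rendall, \emph{The Cauchy problem for the Einstein equations}, Lecture Notes in Phys. 540, Springer, 2000, 127--223.

\bibitem{GT} R. G\'erard and H. Tahara, \emph{Singular Nonlinear Partial Differential Equations}, Vieweg, 1996.

\bibitem{HHM} Z. Hao, W. Huo and S. Miao, \emph{Well-posedness for the free boundary barotropic fluid model in general relativity}, arXiv:2410.01616.

\bibitem{KE} S. Kind and J. Ehlers, \emph{Initial-boundary value problem for the spherically symmetric Einstein equations for a perfect fluid}, Classical Quantum Gravity 10 (1993), 2123--2136.

\bibitem{Mak} T. Makino, \emph{On spherically symmetric solutions of the Einstein--Euler equations}, Kyoto J. Math. 56 (2016), 243--282.

\bibitem{Max} D. Maxwell, \emph{Solutions of the Einstein constraint equations with apparent horizon boundaries}, Comm. Math. Phys. 253 (2005), 561--583.

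\bibitem{MS} S. Miao and S. Shahshahani, \emph{Well-posedness for the free boundary hard phase model in general relativity}, arXiv:2112.05285.

\bibitem{Mo} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966, Chapter 6.

\bibitem{Re} A. D. Rendall, \emph{The initial value problem for a class of general relativistic fluid bodies}, J. Math. Phys. 33 (1992), 1047--1053.

\bibitem{Ro} W. Roos, \emph{On the existence of interior solutions in general relativity}, Gen. Relativity Gravitation 7 (1976), 431--444.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem{Y} J. W. York, \emph{Kinematics and dynamics of general relativity}, in: Sources of Gravitational Radiation, Cambridge University Press, 1979, 83--126.

\end{thebibliography}
\end{document}
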